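# Small-time global exact controllability of the Korteweg–de Vries equation by a single point source

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the KdV equation on the circle, forced by one scalar control acting at one point, can be steered from any $L^2$ state to any other in any positive time. We deduce small-time global exact controllability on the circle with a localized control, which answers a question of Laurent, Rosier and Zhang. We also deduce it on an interval with boundary controls only, which answers a question of Cerpa, Rivas and Zhang.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. All states and controls are real. There are two classical control systems for KdV. The first is

$$u_t+uu_x+u_{xxx}=\mathcal Gh:=\gamma\Big(h-\int_{\mathbb T}\gamma h\,dx\Big),\qquad x\in\mathbb T,\tag{1.1}$$

where $\gamma\ge0$ is smooth, $\int\gamma\,dx=1$, and the support of $\gamma$ may be arbitrarily small. The second is posed on $(0,L)$:

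$$y_t+y_x+yy_x+y_{xxx}=0,\qquad y(t,0)=h_1,\quad y(t,L)=h_2,\quad y_x(t,L)=h_3.\tag{1.2}$$

### Previous results

*Small data, any time.* Local exact controllability is due to Russell and Zhang [RZ] for (1.1), and to Rosier [R] and Zhang [Z] for (1.2). Niu, Wang and Xiang [NWX] allow measurable control sets on the circle.

*Large data, large time.* Laurent, Rosier and Zhang [LRZ, Theorem 1.1] proved global exact controllability of (1.1) in a time depending on the size of the data. In their introduction they ask whether the time can be chosen independently of that size. The corresponding large-time theorem holds with three boundary controls, and [CRZ, Open Problem 5.3] asks whether its time can be arbitrarily small.

*Large data, small time.* Chapouly [Cha] proved global exact controllability on an interval using an additional force that acts uniformly on the whole interval. Chen [Che] proved approximate controllability on the circle with a finite-dimensional force that is not localized. Gagnon [Ga] used solitons to control particle trajectories rather than the state.

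*Obstructions.* For the viscous Burgers equation, small-time global controllability fails even with controls at both ends [GI]. For (1.2) with $h_1=h_2=0$ and $L\in2\pi\mathbb N$, controllability fails in every time [ZL].

### New results

Colliander and Kenig [CK] solved boundary problems for KdV by replacing the boundary with a point source. They chose the strength of the source by inverting a linear operator, applied the theory of the initial value problem, and then restricted the solution. We use their forced equation as a control system:

$$q_t+q_{xxx}-6qq_x=g(t)\,\delta(x),\qquad x\in\mathbb T.\tag{1.3}$$

Here $\delta=\sum_ne^{inx}$ is $2\pi$ times the Dirac mass at $0$. Solutions are understood in the Bourgain class of Section 2, where they are unique.

**Theorem 1.** *For every $T>0$ and $q_0,q_1\in L^2(\mathbb T)$ there is $g\in L^2(0,T)$ such that the solution of (1.3) with $q(0)=q_0$ exists on $[0,T]$ and satisfies $q(T)=q_1$.*

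**Theorem 2.** *Let $s\ge0$ and $T>0$, and let $u_0,u_1\in H^s(\mathbb T)$ have the same mean. There is $h\in L^2(0,T;H^s)$ such that the solution $u\in C([0,T];H^s)$ of (1.1) with $u(0)=u_0$ satisfies $u(T)=u_1$.*

**Theorem 3.** *Let $L,T>0$ and $y_0,y_1\in L^2(0,L)$. There are $h_1,h_2,h_3\in L^2(0,T)$ and a solution $y\in C([0,T];L^2)\cap L^2(0,T;H^1)$ of (1.2) with $y(0)=y_0$ and $y(T)=y_1$.*

To my knowledge, these are the first small-time global controllability results for the KdV state that use only localized or boundary controls.

### Method

The main step is to show that the point source can *translate* any state, approximately, by any distance in arbitrarily short time.

1. In time $O(k^{-2})$ the source emits a wave of frequency $k$ and amplitude of order $\alpha k$ (Section 4).
2. Under the free flow, as $k\to\infty$, this wave makes the rest of the solution drift at speed $6\alpha^2$ (Section 5).
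3. The source absorbs the wave. The remaining error is bounded in $L^2$ and tends weakly to zero, and such an error can be removed (Section 3).

Translating the state is equivalent to moving the source, and a movable source can imitate a distributed force (Section 6).

Passing through large auxiliary trajectories follows the spirit of Coron's return method [Co] and of [AS]. The drift is related to Molinet's proof of ill-posedness below $H^{-1}(\mathbb T)$ [Mo]. We also use the quadratic normal form of [BIT], the Miura map [Mi], and a combination of conservation laws of the kind used in stability theory [MS].

## 2. The forced Cauchy problem

Write $[f]$ for the mean of $f$ over $\mathbb T$, and $\|f\|^2=[|f|^2]=\sum|\hat f(n)|^2$. Let $\Pi f=f-[f]$, and let $P_{\le N},P_{>N}$ be the sharp Fourier projections. Put

$$\mathcal L=\partial_t+\partial_x^3,\qquad S(t)=e^{-t\partial_x^3},\qquad \mathcal DH(t)=\int_0^tS(t-t')H(t')\,dt'.$$

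With $\tilde w(\xi,n)$ the space-time Fourier transform, set

$$\|w\|_{X^b}=\|\langle\xi-n^3\rangle^b\tilde w\|_{\ell^2_nL^2_\xi},\qquad \|w\|_Z=\|w\|_{X^{1/2}}+\|\tilde w\|_{\ell^2_nL^1_\xi}.$$

A subscript $\tau$ denotes restriction to $[0,\tau]$. We have $Z_\tau\subset C([0,\tau];L^2)$. We use the standard estimates of Bourgain's theory ([B]; see also [LRZ, §3.1]). There is $\theta>0$ such that, for $\tau\le1$ and $0\le b<1/2$,

$$\|S(t)\varphi\|_{Z_\tau}\lesssim\|\varphi\|,\qquad \|\mathcal DH\|_{Z_\tau}\lesssim\|H\|_{X^{-b}_\tau}\lesssim\tau^b\|H\|_{L^2_{t,x}},\tag{2.1}$$

$$\|\mathcal D\partial_x(\Pi w_1\,\Pi w_2)\|_{Z_\tau}\lesssim\tau^\theta\|w_1\|_{X^{1/2}_\tau}\|w_2\|_{X^{1/2}_\tau}.\tag{2.2}$$

Fix $b\in(1/4,1/2)$ with $\kappa:=\theta+2b-1>0$.

Consider $\mathcal Lq-6qq_x=F$. The mean $[q](t)=[q(0)]+\int_0^t[F]$ is determined by the data. Put

$$\sigma(t)=6\int_0^t[q],\qquad F^\sigma(t,x)=F(t,x-\sigma(t)),\qquad w=q^\sigma.$$

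The equation becomes

$$w=S(t)w(0)+\mathcal N+\mathcal DH,\qquad \mathcal N=3\mathcal D\partial_x(\Pi w)^2,\qquad H=F^\sigma.\tag{2.3}$$

We call $q$ a solution on $[0,T]$ if $w\in Z_T$ solves (2.3).

**Lemma 2.1.** *Let $\tau\le1$ and $g\in L^2(0,\tau)$, extended by zero. Let $\mu$ be a distribution on $\mathbb T$ with $|\hat\mu|\le1$, and let $\sigma(0)=0$, $|\sigma'|\le K$. For $N\ge5$,*

$$\|P_{\le N}(g\mu)^\sigma\|^2_{X^{-b}_\tau}\lesssim\sum_{|n|\le N}\|ge^{-in\sigma-in^3t}\|^2_{H^{-b}(\mathbb R)},\tag{2.4}$$

$$\|P_{>N}(g\mu)^\sigma\|_{X^{-b}_\tau}\lesssim_K\tau^b\|\hat g\|_{L^2(|\xi|\ge N^3/2)}+N^{1/2-2b}\|g\|_{L^2}.\tag{2.5}$$

*In particular $\|(g\mu)^\sigma\|_{X^{-b}_\tau}\lesssim_K\|g\|_{L^2}$. Moreover, within this class:*

*(a) $(g\mu)^\sigma$ is continuous in $X^{-b}_\tau$ under $L^2$ convergence of $g$, pointwise convergence of $\hat\mu$, and uniform convergence of $\sigma$.*

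*(b) If $g_j\rightharpoonup0$, then $\limsup\|(g_j\delta)^{\sigma_j}\|_{X^{-b}_\tau}\lesssim_K\tau^b\sup\|g_j\|_{L^2}$.*

*Proof.* Estimate (2.4) follows from the definition of the norm.

Let $Q_n$ project onto the time frequencies $|\xi-n^3|\le2\langle n\rangle^2$. These intervals have bounded overlap. By (2.1), replacing $g$ by $Q_ng$ in the $n$th mode gives the first term of (2.5).

For the rest, extend $\sigma$ by constants and mollify, writing $e^{-in\sigma}=e_1+e_2$. Here $e_1$ is bounded with spectrum in $|\xi|\le\langle n\rangle^2$, and $|e_2|\lesssim K\langle n\rangle^{-1}$. The function $e_1e^{-in^3t}(1-Q_n)g$ has spectrum in $|\xi|\ge\langle n\rangle^2$. Hence

$$\|e^{-in\sigma-in^3t}(1-Q_n)g\|_{H^{-b}}\lesssim_K\langle n\rangle^{-2b}\|g\|_{L^2}.$$

Square summation proves (2.5).

In (a), the tails (2.5) are uniformly small and each fixed mode converges. In (b), each fixed mode tends to zero, because $\{\sigma_j\}$ is precompact in the uniform norm and $L^2(0,\tau)\subset H^{-b}(\mathbb R)$ is compact. Now let $N\to\infty$. ∎

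**Lemma 2.2.** *There is $c_0>0$ with the following property. If $\tau\le1$, $\|w(0)\|+\|H\|_{X^{-b}_\tau}\le A$ and $\tau^\theta A\le c_0$, then (2.3) has a unique solution in $Z_\tau$, and*

$$\|w\|_{Z_\tau}\lesssim A,\qquad\|\mathcal N\|_{Z_\tau}\lesssim\tau^\theta A^2.$$

*On this set of data, $H\mapsto\mathcal N(\tau)\in L^2$ is weakly sequentially continuous.*

*Proof.* All but the last assertion follow from the contraction principle.

Let $H_j\rightharpoonup H$, and pass to a subsequence with $w_j\rightharpoonup w$ in $X^{1/2}_\tau$. Write $\hat w_j(t,n)=e^{in^3t}f^j_n(t)$. Then $\sum_n\|f_n^j\|^2_{H^{1/2}}$ is bounded, and each $f^j_n$ converges in $L^2(0,\tau)$. The $n$th coefficient of $S(-t)\mathcal N_j(t)$ is

$$3in\sum_{n_1+n_2=n,\ n_1n_2\ne0}\int_0^te^{-3inn_1n_2t'}f^j_{n_1}f^j_{n_2}\,dt'.$$

Multiplication by $1_{[0,t]}$ is bounded on $H^{1/4}$, so each integral is at most
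$$C\langle nn_1n_2\rangle^{-1/4}\|f^j_{n_1}\|_{H^{1/4}}\|f^j_{n_2}\|_{H^{1/4}}.$$
The series therefore converges uniformly in $j$, and we may pass to the limit for each $t$. Thus $w$ solves (2.3). It lies in $Z_\tau$ by (2.1) and (2.2), and uniqueness finishes the proof. ∎

We will often use Lemma 2.2 with $A=O(\tau^{b-1/2})$ and $\tau$ small. In that case $\|\mathcal N\|_{Z_\tau}=O(\tau^\kappa)$.

The contraction argument has the usual consequences.

* A solution continues as long as its $L^2$ norm stays bounded. In particular, controls can be concatenated.
* (*Stability.*) The set of $(w(0),H)\in L^2\times X^{-b}_T$ for which the solution exists on $[0,T]$ is open, and $w\in Z_T$ depends continuously on these data.

We also use the classical facts that smooth data and forces give global smooth solutions, and that free KdV and defocusing mKdV are globally well posed in $H^2$ and $H^3$ respectively [B].

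## 3. Removing high frequencies

**Proposition 3.1.** *Let $T,\varepsilon>0$. The following hold for (1.3).*

*(i) If $q^j\rightharpoonup q^\infty$ in $L^2$, then for all large $j$ the state $q^j$ can be steered exactly, in time at most $T$, to a trigonometric polynomial within $\varepsilon$ of $q^\infty$.*

*(ii) Every sufficiently small state in $L^2$ can be steered exactly to $0$ in time at most $T$.*

*Proof.* For $|\sigma'|\le K$ define $M_\sigma g=S(-\tau)\mathcal D(g\delta)^\sigma(\tau)$, so that

$$\widehat{M_\sigma g}(n)=\int_0^\tau ge^{-in\sigma-in^3t}\,dt.$$

We have $|m^3-n^3|\ge\frac12|m-n|(m^2+n^2)$. One integration by parts gives

$$\Big|\int_0^te^{i(m-n)\sigma+i(m^3-n^3)t'}dt'\Big|\lesssim_K\frac1{m^2+n^2}\qquad(m\ne n,\ t\le1).\tag{3.1}$$

Hence $M_\sigma M_\sigma^*=\tau I+E_\sigma$, where the entries of $E_\sigma$ are dominated by a fixed square-summable matrix. So $E_\sigma$ is norm continuous in $\sigma$ for uniform convergence, and $\|E_\sigma P_{>N}\|\to0$ uniformly in $\sigma$. By Lemma 2.1(a), $M_\sigma$ is strongly continuous in $\sigma$.

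For an initial state $q_0$ and a control $g$, with associated $\sigma$, equation (2.3) reads

$$S(-\tau)w(\tau)=d(g)+M_\sigma g,\qquad d(g)=q_0+S(-\tau)\mathcal N(\tau).\tag{3.2}$$

(i) Let $q_0=q^j$, $R=\sup\|q^j\|$ and $K=6(R+1)$. For $0<\eta\le1$ consider the weakly compact convex set

$$\mathcal K=\Big\{g:\ \|g\|_{L^2(0,\tau)}\le2(R+1)\tau^{-1/2},\ \ \sup_t\Big|\int_0^tg\Big|\le\eta\Big\}.$$

On $\mathcal K$ we have $|\sigma'|\le K$. By Lemma 2.1(b), if $\eta=\eta(\tau,R)$ is small, then $\|(g\delta)^\sigma\|_{X^{-b}_\tau}\le C_R\tau^{b-1/2}$ on $\mathcal K$. For small $\tau$, Lemma 2.2 then gives a solution with $\|d(g)-q_0\|\le C_R\tau^\kappa\le1$.

Let $P=P_{>N}$, with $N$ so large that $\|E_\sigma P\|\le\tau/2$. Define

$$e=(\tau+PE_\sigma P)^{-1}Pd(g),\qquad\Phi(g)=-M_\sigma^*e.$$

Then $e=Pe$, $\|e\|\le2(R+1)/\tau$, and $\|\Phi(g)\|^2_{L^2}=\langle Pd,e\rangle\le2(R+1)^2/\tau$. By (3.1) with $m=0$, we have $|\int_0^t\Phi(g)|\lesssim_KN^{-3/2}\|e\|$. So $\Phi$ maps $\mathcal K$ into itself for large $N$, independently of $j$.

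If controls converge weakly in $\mathcal K$, then their shifts $\sigma$ converge uniformly and the forces $(g\delta)^\sigma$ converge weakly. Thus $\Phi$ is weakly continuous, by Lemma 2.2 and the continuity of $E_\sigma$ and $M_\sigma$. The Schauder–Tychonoff theorem gives a fixed point. For it, (3.2) becomes

$$S(-\tau)w(\tau)=P_{\le N}(d-E_\sigma e).$$

So $q(\tau)$ is a trigonometric polynomial, and

$$\|q(\tau)-q^\infty\|\le C_R\tau^\kappa+\sup_{|x_0|\le K\tau}\|S(\tau)q^\infty(\cdot+x_0)-q^\infty\|+\|E_\sigma P\|\|e\|+\|P_{\le N}q^j-q^\infty\|.$$

Choose first $\tau$ small, then $N$ large, then $j$ large.

(ii) Fix $\tau\le\min(T,1)$. The numbers $n^3$ are distinct and their gaps tend to infinity. Ingham's inequality in the form of [H] therefore says that $M_0M_0^*$ is invertible. So $M_\sigma M_\sigma^*$ is uniformly invertible when $\|\sigma'\|_\infty$ is small.

Use $\Phi$ with $P=I$ on the ball $\|g\|_{L^2}\le\varrho$, for $\|q_0\|\le\varrho^2$. Here $\|\sigma'\|_\infty\lesssim\varrho$ and $\|d(g)\|\lesssim\varrho^2$. Hence $\|\Phi(g)\|_{L^2}\le C_\tau\varrho^2\le\varrho$ for small $\varrho$. A fixed point gives $w(\tau)=0$. ∎

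## 4. Emitting and absorbing a wave

In Sections 4 and 5, $k$ is a large integer and implicit constants do not depend on $k$. Let $B=\{n:3k/4\le|n|\le5k/4\}$, and let $\mathcal A$ be the space of real functions with spectrum in $B$. Put

$$\|a\|_*^2=\sum_n\langle|n|-k\rangle^2|\hat a(n)|^2,\qquad\|z\|^2_{s,k}=\sum_n\langle n/k\rangle^{2s}|\hat z(n)|^2.$$

By Cauchy–Schwarz, $\sum|\hat a(n)|\lesssim\|a\|_*$ and $\|z\|_\infty\lesssim k^{1/2}\|z\|_{1,k}$. Let $t_k=\ell/k^2$, where $\ell$ is an absolute constant chosen below.

**Lemma 4.1.** *Let $a^\pm\in\mathcal A$ with $\|a^\pm\|_*\lesssim1$. There is a real $G\in C_c^\infty(0,t_k)$ such that the solution of*

$$\mathcal Lp=-G\delta'',\qquad p(0)=a^-$$

*satisfies $\|p(t_k)-a^+\|_{3,k}\lesssim k^{-1}$. Moreover, on $[0,t_k]$ and for each $j\ge0$,*

$$|G^{(j)}|+\|\partial_t^jp\|_\infty\lesssim_jk^{3j}.\tag{4.1}$$

*Proof.* Fix a real $\chi_1\in C_c^\infty(0,1)$ of integral one, and put $\chi(t)=\ell^{-1}\chi_1(t/\ell)$. We look for

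$$G=\sum_{m\in B}d_mG_m,\qquad G_m(t)=\chi(k^2t)e^{im^3t}.$$

Then

$$e^{-in^3t_k}\hat p(t_k,n)=\hat a^-(n)+\frac{n^2}{k^2}\sum_{m\in B}\Gamma_{nm}d_m,\qquad\Gamma_{nm}=\hat\chi\Big(\frac{n^3-m^3}{k^2}\Big).$$

For $m\in B$ and all $n$,

$$|n^3-m^3|\ge\tfrac14|n-m|(n^2+k^2).\tag{4.2}$$

Thus $\Gamma_{mm}=1$, while $|\Gamma_{nm}|\le C(\ell|n-m|)^{-4}\langle n/k\rangle^{-8}$ for $n\ne m$. Also $\langle|n|-k\rangle\le2\langle n-m\rangle\langle|m|-k\rangle$. By Young's inequality we can fix $\ell$ so that the matrix $(\langle n/k\rangle^8\Gamma_{nm})_{n\ne m}$ has norm at most $1/2$ for $\|\cdot\|_*$.

A Neumann series now gives a unique $d$ with $\hat p(t_k,n)=\hat a^+(n)$ for all $n\in B$, and $\|d\|_*\lesssim1$. Uniqueness gives $d_{-m}=\overline{d_m}$, so $G$ is real. Outside $B$ the weight $\langle|n|-k\rangle$ is at least $k/4$, which proves the estimate at time $t_k$.

Since $\sum|d_m|+\sum|\hat a^-(m)|\lesssim1$, it suffices to prove (4.1) for the solution $p_m$ with source $G_m$ and zero data. Its $m$th coefficient is $O(1)$. For $n\ne m$, two integrations by parts and (4.2) give

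$$\hat p_m(t,n)=n^2\int_0^te^{in^3(t-t')}G_m\,dt'=iG_m(t)\frac{n^2}{n^3-m^3}+O(|n-m|^{-2}).$$

Now use
$$\frac{n^2}{n^3-m^3}=\frac13\sum_{\omega^3=1}\frac1{n-\omega m}.$$
The series $\sum_{n\ne m}e^{inx}/(n-m)$ is a modulated sawtooth function, so it is bounded. For $|\operatorname{Im}\zeta|\ge1$, the function

$$\sum_n\frac{e^{inx}}{n-\zeta}=\frac{2\pi i\,e^{i\zeta x}}{1-e^{2\pi i\zeta}}\qquad(0<x<2\pi)$$

is uniformly bounded. Hence $\|p_m\|_\infty\lesssim1$. Finally, $k^{-3j}G_m^{(j)}$ has the same form as $G_m$, with a profile bounded in $C_c^\infty(0,\ell)$. The same argument therefore bounds $k^{-3j}\partial_t^jp_m$. ∎

**Proposition 4.2.** *Let $a^\pm\in\mathcal A$ and $z^-\in L^2$ satisfy $\|a^\pm\|_*+\|z^-\|\lesssim1$. For large $k$ there is $g\in C_c^\infty(0,t_k)$ that steers (1.3), in time $t_k$,*

$$\text{from}\quad a^-_x+(a^-)^2+z^-\quad\text{to}\quad a^+_x+(a^+)^2+z^+,$$

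*where $\|z^+\|\lesssim1$ and $z^+-z^-\rightharpoonup0$ as $k\to\infty$. If also $\|z^-\|_{3,k}\lesssim1$, then $\|z^+\|_{2,k}\lesssim1$.*

*Proof.* **The linear wave.** Take $G,p$ from Lemma 4.1 and put $W=p_x+G\delta$. Then

$$\mathcal LW=G'\delta,\qquad W_{xx}=-p_t.$$

So $W$ and $W_x$ are continuous on $\mathbb T$, and $p$ jumps by $-2\pi G$ at $0$. On $(0,2\pi)$ we have $p_x=W$ and $p_{xxx}=-p_t$. Interpolation on this interval and (4.1) give

$$\|\partial_t^j\partial_x^iW\|_\infty\lesssim k^{1+i+3j},\qquad i=0,1,2.\tag{4.3}$$

**The quadratic correction.** Away from $x=0$ we have $\mathcal L(p^2)=6p_xp_{xx}=3(W^2)_x$. Taking the jumps into account, we obtain on $\mathbb T$

$$\mathcal L(p^2)=3(W^2)_x+J_0\delta''+J_1\delta'+J_2\delta,$$

where

$$J_0=-G\,\big(p(t,0+)+p(t,0-)\big),\qquad J_1=-2GW(t,0),\qquad J_2=-2GW_x(t,0).$$

Thus $J_i\in C_c^\infty(0,t_k)$ and $|J_i^{(j)}|\lesssim k^{i+3j}$. The term $J_2\delta$ will be put into the control. To remove the other two, let $\mathcal Lc=-J_0\delta''-J_1\delta'$ with $c(0)=0$, that is,

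$$\hat c(t,n)=\int_0^te^{in^3(t-t')}(n^2J_0-inJ_1)\,dt'.$$

For fixed $n$ this is $O(k^{-1})$. To bound $\|c\|$ we use the inequality

$$\sum_n\min(n^2,k^2)\,|\hat f(n^3)|^2\lesssim\|f\|^2_{L^2},\qquad\operatorname{supp}f\subset[0,t_k].\tag{4.4}$$

To prove it, note that the intervals $I_n$ of length $\min(n^2,k^2)$ centered at $n^3$ are disjoint, and
$$|I_n||\hat f(n^3)|^2\lesssim\int_{I_n}\big(|\hat f|^2+k^4|\partial_\xi\hat f|^2\big).$$
Summing and applying Plancherel gives (4.4).

Apply (4.4) to $1_{[0,t]}J_i$. This gives

$$\|P_{\le k}c\|\lesssim k\|J_0\|_{L^2}+\|J_1\|_{L^2}\lesssim1.$$

For $|n|>k$, first integrate by parts once. The boundary term is $O(|n|^{-1})$, and (4.4) gives

$$\|P_{>k}c\|\lesssim k^{-1/2}+k^{-2}\|J_0'\|_{L^2}+k^{-3}\|J_1'\|_{L^2}\lesssim1.$$

The same argument gives $\|\partial_t^jc\|\lesssim k^{3j}$. Hence $\rho=p^2+c$ satisfies

$$\mathcal L\rho=3(W^2)_x+J_2\delta,\qquad\|\partial_t^j\rho\|\lesssim k^{3j}.$$

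Solving this equation for $\rho_{xxx}$ on the modes $|n|>k$, and using (4.3), improves the bound to

$$\|\partial_t^j\rho\|_{2,k}\lesssim k^{3j}.\tag{4.5}$$

**The remainder.** Choose $g=G'+J_2$, and write $q=U+r$ with $U=W+\rho$. Then $r(0)=z^-$ and

$$\mathcal Lr=3(q^2-W^2)_x=6(Ur)_x+6rr_x+f,\qquad f=3(2W\rho+\rho^2)_x.\tag{4.6}$$

By (4.3) and (4.5), for $i,j\in\{0,1\}$,

$$\|\partial_t^j\partial_x^iU\|_\infty\lesssim k^{1+i+3j},\qquad\|\partial_t^jf\|\lesssim k^{2+3j}.\tag{4.7}$$

We first estimate $r$ as if it were smooth. The energy identity gives $\frac d{dt}\|r\|\lesssim k^2(\|r\|+1)$. Since $t_k=\ell/k^2$, it follows that $\|r\|\lesssim1$ on $[0,t_k]$.

Suppose in addition that $\|z^-\|_{3,k}\lesssim1$, and put $\Theta=k^{-3}\|r_t\|$. By (4.6), $\Theta(0)\lesssim1$. Since $\|r\|\lesssim1$, interpolation gives $\|r_x\|\lesssim\|r_{xxx}\|^{1/3}$ and $\|r\|_\infty\lesssim1+\|r_{xxx}\|^{1/6}$. So (4.6) implies $\|r\|_{3,k}\lesssim1+\Theta$. Differentiating (4.6) in time gives

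$$\mathcal Lr_t=6\big((U+r)r_t\big)_x+6(U_tr)_x+f_t.$$

The energy identity for this equation yields

$$\Theta'\lesssim k^2(1+\Theta)+k^{3/2}(1+\Theta)^2.$$

For large $k$, a continuity argument gives $\Theta\lesssim1$ on $[0,t_k]$. Hence $\|r\|_{3,k}\lesssim1$.

To justify these estimates, fix $k$ and let $q^N$ be the global smooth solution with data $P_{\le N}q(0)$ and force $gP_{\le N}\delta$. Put $U^N=P_{\le N}U$. Then $q^N-U^N$ solves the last form of (4.6), with $U^N$ in place of $U$ and
$$f^N=3\big((U^N)^2-P_{\le N}(W^2)\big)_x$$
in place of $f$. We have $U^N\to U$ in $C^1_tH^2$ and $f^N\to f$ in $C^1_tL^2$. So (4.7) and the estimates above hold for all large $N$. By stability, $q^N\to q$ in $C_tL^2$ on every compact interval on which $q$ exists. Thus $q$ stays bounded in $L^2$, exists on $[0,t_k]$, and inherits the estimates.

**The final state.** Put $e=p(t_k)-a^+$. At time $t_k$,

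$$z^+=e_x+\big(\rho-(a^+)^2\big)+r=e_x+2a^+e+e^2+c+r.$$

The first expression gives both norm bounds. Since $\|q^2-W^2\|_{L^1}\lesssim k$, equation (4.6) shows that each fixed Fourier coefficient of $r$ changes by $O(kt_k)=O(k^{-1})$. The second expression now gives $z^+-z^-\rightharpoonup0$. ∎

## 5. The drift caused by the wave

Let $\Psi_t$ denote the flow of (1.3) with $g=0$.

**Proposition 5.1.** *Fix $\varphi\in C^\infty(\mathbb T)$, $\alpha\ge0$ and $\tau>0$. Let $a^0=\sqrt2\,\alpha\cos kx$, and let $z^0=z^0_k$ satisfy $\|z^0\|_{2,k}\lesssim1$ and $z^0\rightharpoonup\varphi$. Then*

$$\Psi_\tau\big(a^0_x+(a^0)^2+z^0\big)=a_x+a^2+z,$$

*where $a\in\mathcal A$, $\|a\|_*+\|z\|\lesssim1$, and $z\rightharpoonup(\Psi_\tau\varphi)(\cdot+6\alpha^2\tau)$ as $k\to\infty$.*

*Proof.* Let $q(t)$ be the free solution. For each $t$, define $a(t)\in\mathcal A$ by $a_x=P_Bq$, where $P_B$ projects onto the frequencies in $B$. Put $z=q-a_x-a^2$.

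**Step 1: the wave stays near frequency $k$.** The quantities

$$I_0=[q^2],\qquad I_1=[q_x^2+2q^3],\qquad I_2=[q_{xx}^2+10qq_x^2+5q^4]$$

are conserved. In particular $\|q\|\lesssim k$. Put $D=1+k^{-2}\partial_x^2$ and $Y=\|Dq\|$. Using $[qq_x^2]=-\frac12[q^2q_{xx}]$, we find

$$\Lambda:=I_0-2k^{-2}I_1+k^{-4}I_2=Y^2-5k^{-2}[q^2Dq]+k^{-2}[q^3]+5k^{-4}[q^4].$$

The symbol of $D$ has modulus at least $\big||n|-k\big|/k$. Consequently

$$\|a\|_*\lesssim1+Y,\qquad\|q-a_x\|\le4Y,\qquad\|Da\|\lesssim Y/k.$$

Splitting the Fourier series at $\big||n|-k\big|=1+Y$ gives $\sum|\hat q(n)|\lesssim k(1+Y)^{1/2}$. Hence $q^2$, $qa_x$ and $a_x^2$ have $L^2$ norms $O(k^2(1+Y)^{1/2})$.

No three elements of $B$ sum to zero, so $[a_x^3]=0$. Therefore $[q^3]=[(q-a_x)(q^2+qa_x+a_x^2)]$. Altogether,

$$|\Lambda-Y^2|\lesssim(1+Y)^{3/2}.$$

Since $Da^0=0$, we have $Y(0)\lesssim1$. Conservation of $\Lambda$ gives $Y\lesssim1$ for all times. Thus

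$$\|a\|_*+\|a\|_\infty+\|z\|+k\|Da\|\lesssim1.\tag{5.1}$$

At time zero, $\|a(0)-a^0\|\lesssim k^{-1}$ and $z(0)=(1-P_B)z^0+(a^0)^2-a(0)^2$. Hence

$$[a(0)^2]\to\alpha^2,\qquad z(0)\rightharpoonup\varphi.\tag{5.2}$$

**Step 2: compactness in the Miura variable.** Let $\lambda_k$ be the lowest eigenvalue of $-\partial_x^2+q(0)$ on $\mathbb T$, with eigenfunction $\psi>0$. The quadratic form of this operator is
$$\phi\mapsto\big[(\phi_x-a(0)\phi)^2+z(0)\phi^2\big].$$
By (5.1) and the Gagliardo–Nirenberg inequality, $\lambda_k$ is bounded below. Testing with $\phi=1$ bounds it above.

Let $v\in C_tH^3$ solve

$$\mathcal Lv=2(v^3)_x+6\lambda_kv_x,\qquad v(0)=\psi_x/\psi.\tag{5.3}$$

By Miura's identity, $v_x+v^2+\lambda_k$ solves free KdV. It equals $q$ initially, hence for all times. In particular $\|v\|^2=[q]-\lambda_k$ is bounded and constant in time.

The function $y=v-a$ is therefore bounded in $L^2$, and it satisfies

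$$y_x+y^2+2ay+\lambda_k=z.\tag{5.4}$$

Multiplying by $y_x$ and averaging gives $\|y_x\|\le\|z\|+2\|a\|_\infty\|y\|\lesssim1$. So $y$ is bounded in $L^\infty_tH^1$, and $v$ is uniformly bounded.

For fixed $n$ and large $k$ we have $\hat y(n)=\hat v(n)$, which is uniformly Lipschitz in $t$ by (5.3). By Arzelà–Ascoli, along a subsequence,

$$y\to\bar y\ \text{ uniformly on }[0,\tau]\times\mathbb T,\qquad\lambda_k\to\lambda,\qquad a^2\overset{*}{\rightharpoonup}\beta\ \text{ in }L^\infty_{t,x},$$

with $\bar y\in L^\infty_tH^1$. Both $a$ and $a^3$ are bounded and have spectrum in $|n|\ge k/4$, so they tend weakly to zero. Thus

$$v\rightharpoonup\bar y,\qquad v^3\rightharpoonup\bar y^3+3\beta\bar y.\tag{5.5}$$

**Step 3: $\beta=\alpha^2$.** Equation (5.3) has the local conservation law

$$\mathcal L(v^2)-(3v^4+6\lambda_kv^2)_x=3(v_x^2)_x.$$

Since $v$ is bounded, $\partial_x(k^{-2}v_x^2)\to0$ in distributions. On the other hand, $k^{-2}(v_x^2-a_x^2)\to0$ in $L^1$, and by (5.1)

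$$k^{-2}a_x^2=a^2+\tfrac12k^{-2}(a^2)_{xx}-a\,Da\ \longrightarrow\ \beta$$

in distributions. Hence $\beta$ depends only on $t$. By (5.3) and (5.5),

$$\mathcal L\bar y=6\big(\bar y^2+\beta(t)+\lambda\big)\bar y_x.\tag{5.6}$$

The right side lies in $L^\infty_tL^2$, so the energy identity is valid. It shows that $\|\bar y\|$ is constant. Now $[a^2]=\|v\|^2-\|y\|^2-2[ay]$, where $\|v\|$ is constant and $[ay]=O(k^{-1})$. Together with (5.2), this gives $[a(t)^2]\to\alpha^2$ uniformly in $t$. So $\beta=\alpha^2$.

**Step 4: identification of the limit.** By (5.4), for every $t$,

$$z(t)\rightharpoonup\bar z(t):=\bar y_x+\bar y^2+\lambda.$$

Since $\bar z(0)=\varphi$, the function $\bar y(0)$ is smooth. Let $\tilde y$ be the smooth solution of (5.6) with the same initial value, and put $e=\bar y-\tilde y$. As $e$ is bounded,

$$\tfrac12\tfrac d{dt}\|e\|^2=[6\tilde y\tilde y_xe^2+2\tilde y_xe^3]\lesssim\|e\|^2.$$

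Thus $\bar y=\tilde y$. Miura's identity now gives $\mathcal L\bar z=6\bar z\bar z_x+6\alpha^2\bar z_x$, so $\bar z(t)=(\Psi_t\varphi)(\cdot+6\alpha^2t)$. This limit does not depend on the subsequence. ∎

## 6. Proof of Theorem 1

For $u,u'\in L^2$, write $u\rightsquigarrow u'$ if for all $T,\varepsilon>0$ some control steers (1.3), in time at most $T$, from $u$ to within $\varepsilon$ of $u'$. The set of such $u'$ is closed. The relation is transitive, by stability and Lemma 2.1(a).

**Proposition 6.1.** *For all $u\in L^2$ and $x_0\in[0,2\pi)$, we have $u\rightsquigarrow u(\cdot+x_0)$.*

*Proof.* Apply Proposition 3.1(i) to a constant sequence. It steers $u$ exactly, in a short time, to a trigonometric polynomial $\varphi$ close to $u$. Choose a small $\tau$ with $\Psi_\tau\varphi$ close to $\varphi$, and set $\alpha^2=x_0/(6\tau)$. For large $k$, proceed as follows.

1. Apply Proposition 4.2 with $a^-=0$, $z^-=\varphi$ and $a^+=\sqrt2\,\alpha\cos kx$. The resulting states satisfy the hypotheses of Proposition 5.1.
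2. Use $g=0$ for time $\tau$. This gives the state $a_x+a^2+z$ of Proposition 5.1.
3. Apply Proposition 4.2 with $a^-=a$, $z^-=z$ and $a^+=0$.

These steps take time $\tau+2t_k$. As $k\to\infty$, the states reached converge weakly in $L^2$ to $(\Psi_\tau\varphi)(\cdot+x_0)$. For large $k$, Proposition 3.1(i) steers them in a short time to states close to this limit in norm. ∎

**Proposition 6.2.** *Let $u\in L^2$ and $c\in\mathbb R$, and let $\varphi>0$ be smooth with $[\varphi]=1$. Then $u\rightsquigarrow u+c\varphi$.*

*Proof.* First consider the distributed force $F=(c/\tau)\varphi$ on $[0,\tau]$. Its shift $\sigma$ has a Lipschitz constant independent of $\tau$, and $\|F^\sigma\|_{X^{-b}_\tau}\lesssim\tau^{b-1/2}$. As $\tau\to0$ we have $\mathcal DF^\sigma(\tau)\to c\varphi$, and $\mathcal N=O(\tau^\kappa)$ by Lemma 2.2. So the final state tends to $u+c\varphi$. Fix a small $\tau$.

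Next we replace $F$ by a moving point source. Divide $[0,\tau]$ into $\nu$ intervals $I_j$ of length $h=\tau/\nu$. Choose independent random points $x_j$ with law $\varphi\,dx/2\pi$, and put

$$F_\nu=\frac c\tau\sum_{j=1}^\nu1_{I_j}(t)\,\delta(x-x_j).$$

Then $\mathbb EF_\nu=F$. Also $[F_\nu]=[F]$, so $\sigma$ is unchanged.

A function bounded by $1_{I_j}$ has squared $H^{-b}$ norm $O(h^{1+2b})$, by Sobolev embedding. So (2.4) and (2.5), with $N\approx h^{-1/2}$, give

$$\big\|(1_{I_j}\delta(\cdot-x_j))^\sigma\big\|^2_{X^{-b}_\tau}\lesssim Nh^{1+2b}+N^{-3}+N^{1-4b}h\lesssim h^{1/2+2b}.$$

By independence in the Hilbert space $X^{-b}_\tau$,

$$\mathbb E\|F_\nu^\sigma-F^\sigma\|^2_{X^{-b}_\tau}\lesssim_\tau h^{2b-1/2}\to0.$$

By stability, for some $\nu$ and some choice of the points, the solution forced by $F_\nu$ exists on $[0,\tau]$ and ends close to $u+c\varphi$. Let $u=u^0,u^1,\dots,u^\nu$ be its values at the partition times.

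The constant control $c/\tau$ in (1.3) steers $u^{j-1}(\cdot+x_j)$ to $u^j(\cdot+x_j)$ in time $h$. Apply Proposition 6.1 before and after this step, and use stability. For each neighborhood of $u^j$ we obtain a control, of duration at most $2h$, that sends a neighborhood of $u^{j-1}$ into it. Choosing these controls backwards from $j=\nu$, we steer $u$ arbitrarily close to $u^\nu$ in time at most $2\tau$. ∎

*Proof of Theorem 1.* Every smooth function is a difference of two positive smooth functions. So Proposition 6.2 gives $u\rightsquigarrow u'$ for all $u,u'\in L^2$. With Proposition 3.1(ii), every state can be steered exactly to $0$ in time $T/2$, waiting at $0$ if necessary.

Equation (1.3) is invariant under $q(t,x)\mapsto q(T-t,-x)$, $g(t)\mapsto-g(T-t)$. Steer both $q_0$ and $q_1(-\cdot)$ to $0$, reverse the second trajectory, and concatenate. ∎

## 7. Localized controls and boundary controls

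**Lemma 7.1.** *Let $q_0\in H^3$, $q_1\in L^2$ and $T,\varepsilon>0$. There is $g\in C_c^\infty(0,T)$ such that the solution of (1.3) from $q_0$ lies in $L^\infty(0,T;H^2)$ and satisfies $\|q(T)-q_1\|<\varepsilon$. If $q_0$ is smooth, then $q$ is smooth on $[0,T]\times(\mathbb T\setminus\{0\})$.*

*Proof.* Theorem 1, density and stability give $g\in C_c^\infty(0,T)$ with $\|q(T)-q_1\|<\varepsilon$. It remains to prove the regularity.

Let $q^N$ be the smooth solution with data $P_{\le N}q_0$ and force $gP_{\le N}\delta$. Then $w^N=(q^N)^\sigma$ converges to $w$ in $Z_T$. We show by induction that $Q_j=\partial_t^jq^N$ is bounded in $L^\infty_tL^2$, uniformly in $N$, if $q_0\in H^{3j}$. The case $j=0$ is known.

Assume the claim for orders below $j$. The equation gives

$$\|\partial_x^2Q_i\|\lesssim1+\|Q_{i+1}\|+\|\partial_t^i(q^N)^2\|.$$

By interpolation, $Q_i$ is bounded in $H^2$ for $i\le j-2$, and $\|Q_{j-1}\|_{H^2}\lesssim1+\|Q_j\|$. The function $\zeta=Q_j^\sigma$ has mean $g^{(j-1)}$ and solves

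$$\mathcal L\zeta=6\partial_x(\Pi w^N\,\Pi\zeta)+(g^{(j)}P_{\le N}\delta)^\sigma+f^\sigma,$$

where

$$f=6g^{(j-1)}q^N_x+3\partial_x\sum_{0<i<j}\binom jiQ_iQ_{j-i}.$$

The preceding bounds and interpolation give $\|f\|\lesssim1+\|\zeta\|$. On an interval $[t_0,t_0+\tau]$, estimates (2.1), (2.2) and Lemma 2.1 yield

$$\|\zeta\|_Z\lesssim\|\zeta(t_0)\|+1+(\tau^\theta+\tau^b)\|\zeta\|_Z,$$

uniformly in $N$. Take $\tau$ small and iterate. The initial value $\zeta(0)$ is bounded because $q_0\in H^{3j}$ and $g$ vanishes near $0$. This proves the claim.

The case $j=1$ gives $q\in L^\infty_tH^2$. For smooth $q_0$, all time derivatives of $q$ lie in $L^\infty_tH^2$. The equation then gives smoothness away from $x=0$. ∎

### Proof of Theorem 2

Put $u=-6q$ and rescale $h$, so that $\mathcal Lq-6qq_x=\mathcal Gh$. The mean $m=[q]$ is constant, and $\sigma=6mt$. After a translation, $\gamma(0)>0$. Time reversal only replaces $\gamma(x)$ by $\gamma(-x)$. So it suffices to steer any $H^s$ state to the constant $m$ in arbitrarily short time, with $h\in L^2_tH^s$.

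Estimates (2.1) and (2.2), and hence the bounds of Lemma 2.2, hold with the weight $\langle n/k\rangle^s$ inserted, uniformly in $k\ge1$. This is the usual persistence of regularity: the proof of (2.2) estimates moduli of Fourier transforms, and $\langle(n_1+n_2)/k\rangle^s\lesssim\langle n_1/k\rangle^s\langle n_2/k\rangle^s$.

Let $Mh=S(-\tau)\mathcal D(\mathcal Gh)^\sigma(\tau)$. The operator $\mathcal G$ is self-adjoint and bounded on $H^s$, so $M^*:H^s\to L^2(0,\tau;H^s)$ has norm $O(\tau^{1/2})$. On mean-zero functions, write $MM^*=\Delta+E$, where $\Delta$ is the diagonal part in the Fourier basis.

The entries of $\Delta$ are $\tau\|\mathcal Ge^{inx}\|^2\approx\tau$ for $n\ne0$. The numbers $\langle\mathcal Ge^{inx},\mathcal Ge^{in'x}\rangle$ decay rapidly in $n-n'$. By (3.1), $E$ therefore gains two derivatives on every Sobolev space.

*Step 1: reaching a smooth state.* For $P=P_{>N}$ with $N$ large, $PMM^*P$ has an inverse of norm $O(\tau^{-1})$ on $PH^s$. Consider the map
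$$h\mapsto-M^*(PMM^*P)^{-1}Pd(h),$$
with $d$ as in (3.2), on a ball $\|h\|_{L^2H^s}\le C\tau^{-1/2}$. By (2.1) and Lemma 2.2, $\|d(h)\|_{H^s}\le\|q_0\|_{H^s}+1$ for small $\tau$. So the map preserves the ball for a suitable $C$. As in Proposition 3.1(i), it has a fixed point, which steers $q_0$ to a trigonometric polynomial $\varphi$.

*Step 2: approaching $m$.* Let $q$ be given by Lemma 7.1 on a short interval $[0,\tau]$, starting from $\varphi$, with target $m$. Take $0\le\chi\in C_c^\infty(\{\gamma>0\})$ equal to $1$ near $0$, and set

$$\tilde q=(1-\chi)q+\chi\big((1-t/\tau)\varphi+(t/\tau)m+c(t)\big),$$

with $c(t)$ chosen so that $[\tilde q]=m$. Then $\tilde q$ is smooth, $\tilde q(0)=\varphi$, and $\|\tilde q(\tau)-m\|\lesssim\varepsilon$. The force $f=\mathcal L\tilde q-6\tilde q\tilde q_x$ is smooth, has mean zero, and is supported in $\operatorname{supp}\chi$. Hence $f=\mathcal G(f/\gamma)$.

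*Step 3: reaching $m$.* By the linear controllability theorem of Russell and Zhang ([RZ]; [LRZ, Theorem 2.1]), $M$ maps onto the mean-zero functions in $L^2$ for every $\tau>0$. So $MM^*$ is invertible there. The identity
$$(MM^*)^{-1}=\Delta^{-1}\big(I-E(MM^*)^{-1}\big)$$
shows that the inverse is also bounded on mean-zero $H^s$. It is therefore bounded for $\|\cdot\|_{s,k}$, uniformly in $k$.

Apply the proof of Proposition 3.1(ii) to $\Pi w$ in this norm. It gives $\varrho>0$, independent of $k$, such that every state of mean $m$ with $\|q-m\|_{s,k}\le\varrho^2$ can be steered to $m$ with $h\in L^2_tH^s$. For a fixed function in $H^s$, the norm $\|\cdot\|_{s,k}$ tends to $\|\cdot\|$ as $k\to\infty$. So this applies to $\tilde q(\tau)$ if $\varepsilon$ is small. ∎

### Proof of Theorem 3

We use two known facts about (1.2).

* With zero boundary data and compatible initial data in $H^j(0,L)$, $j=0,1,2$, there is a local solution in $C_tH^j\cap L^2_tH^{j+1}$, and $y_x(\cdot,0)\in L^2_t$ [BSZ], [R].
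* For all $L,T>0$, any two sufficiently small $L^2$ states are joined in time $T$ by a solution in $C_tL^2\cap L^2_tH^1$, with three controls in $L^2(0,T)$ [Z].

Applying the first fact three times, zero controls bring $y_0$ to an $H^3$ state at some time $t_1<T/3$.

Fix $\lambda>0$ with $\lambda L\le1$. If $q$ solves (1.3), then

$$y(t,x)=-1-6\lambda^2q\big(\lambda^3(t-t_1),\,1+\lambda x\big)$$

solves the equation in (1.2) on $(0,L)$, because the source lies outside $[1,1+\lambda L]$. Extend the state at time $t_1$ to a corresponding $q_0\in H^3(\mathbb T)$. Apply Lemma 7.1 with the constant target $-1/(6\lambda^2)$. By restriction, we reach an arbitrarily small $L^2$ state at time $T/3$. The Dirichlet and Neumann traces of this piece are bounded, since $q\in L^\infty_tH^2$.

Do the same starting from $y_1(L-\cdot)$, and apply the symmetry $(t,x)\mapsto(T-t,L-x)$. This gives a solution on $[2T/3,T]$ from an arbitrarily small state to $y_1$, again with boundary values in $L^2$. The second fact joins the two small states on $[T/3,2T/3]$. ∎
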